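\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rep}{\operatorname{Re}}
\newcommand{\Imp}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mP}{\mathcal P}
\newcommand{\mK}{\mathcal K}
\newcommand{\mV}{\mathcal V}
\newcommand{\mW}{\mathcal W}
\newcommand{\mX}{\mathcal X}
\newcommand{\mB}{\mathcal B}
\newcommand{\mM}{\mathcal M}
\newcommand{\bT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bG}{\mathbb G}

\begin{document}

\title[Instability and stability of weak shock profiles]{Instability and stability of small-amplitude shock profiles in dissipative hyperbolic-hyperbolic systems}
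\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that arbitrarily weak Lax shocks can be unstable in several space dimensions, and we determine when this happens. For $d\ge3$ there is an open set of symmetric hyperbolic systems with convex entropy in which every sufficiently weak shock of a genuinely nonlinear family is unstable, both as a discontinuity and as a profile, whatever the dissipation. Under nondegeneracy assumptions we give a necessary and sufficient condition for spectral stability of weak profiles. It involves only the first two derivatives of the inviscid fluxes at one state. For dissipative hyperbolic-hyperbolic systems we deduce nonlinear instability and stability theorems. In particular, weak noncharacteristic shocks in the causal relativistic fluid models of Freist\"uhler--Temple and Bemfica--Disconzi--Noronha are nonlinearly stable, with no spectral assumption.
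\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study planar shock profiles of small amplitude for hyperbolic-hyperbolic systems
\begin{equation}\label{hh}
\sum_{\alpha=0}^d\partial_{x_\alpha}f^\alpha(u)=\sum_{\alpha,\beta=0}^d\partial_{x_\alpha}\big(B^{\alpha\beta}(u)\partial_{x_\beta}u\big),\qquad u\in\R^n,\quad x_0=t,\quad d\ge2 .
\end{equation}
Systems of this form describe relativistic fluids with causal dissipation \cite{FT14,FT18,BDN18,BDN19}. They regularize the conservation laws
\begin{equation}\label{inv}
\sum_{\alpha=0}^d\partial_{x_\alpha}f^\alpha(u)=0 .
\end{equation}
Sroczinski and Zumbrun \cite{SZ} proved that small-amplitude profiles of \eqref{hh} are nonlinearly stable if they satisfy an Evans function condition. They left open whether that condition holds for all profiles near a stable constant state.

In one dimension, weak shocks of a genuinely nonlinear family are spectrally stable for viscous, relaxation and hyperbolic regularizations \cite{Go,FSz02,PZ04,B24}, and it is natural to expect the same for $d\ge2$. We show that this expectation is false on an open set of systems, and we give the criterion that replaces it.

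\subsection{Main results}
Fix a state $u_*$ and a characteristic family that is genuinely nonlinear and strictly convex in the sense of M\'etivier \cite{Me90}. A wave of \eqref{inv} is \emph{glancing} if it travels along the shock front. We call it \emph{resonant} if, in addition, a weak shock leaves its frequency unchanged to first order. For $d=3$ the glancing directions form curves, so resonances occur robustly at isolated points. To a nondegenerate resonance we attach two explicit real numbers $\kappa_1,\kappa_2$, see \eqref{kappa}, and we call it \emph{amplifying} if $\kappa_1>0>\kappa_2$.

\emph{The criterion} (Theorem \ref{main}). If all resonances are nondegenerate, then all sufficiently weak profiles are spectrally stable if and only if no resonance is amplifying. An amplifying resonance produces, for shocks of amplitude $|h|$, eigenvalues with
\[
\Rep\lambda\sim \mathrm{const}\cdot\kappa_1|\kappa_2|\,|h|^3|\eta|
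\]
at small transverse wave numbers $\eta$. It also makes the inviscid shock unstable in the sense of Hadamard. The criterion does not depend on the dissipation. On bounded sets of frequencies it applies equally to real viscosity and to relaxation.

\emph{Instability is robust} (Theorem \ref{open}). For every $d\ge3$ there is an open set of symmetric hyperbolic systems with convex entropy for which \emph{all} sufficiently weak shocks of one family are unstable. For $d=2$ there is a strictly hyperbolic example with arbitrarily weak unstable shocks.

\emph{Nonlinear dynamics} (Theorem \ref{nonlin}). For \eqref{hh}, these unstable profiles are nonlinearly unstable in $L^2$. If multiplicities are constant and there is neither an amplifying resonance nor one of a borderline ``neutral'' type, then small localized perturbations of weak profiles decay like $(1+t)^{-(d-1)/4}$. Extreme families have no resonances. This gives an unconditional stability theorem for weak shocks in the relativistic models (Corollary \ref{rel}).

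\subsection{Discussion and open problems}
For inviscid shocks, M\'etivier \cite{Me90} proved uniform stability of weak shocks of extreme families. Freist\"uhler and Szmolyan \cite{FSz10} proved the corresponding spectral stability for Laplacian viscosity. Recently Huang and Xu \cite{HX} proved nonlinear stability of weak Navier--Stokes--Fourier shocks in $\R^3$ by energy estimates.

For intermediate families, the closest earlier result is the note \cite{FSz11}. It shows that the Lopatinski determinant of a weak shock can vanish \emph{on the imaginary axis}, by adjoining a decoupled linear system, which is a degenerate resonance in our terminology. Zeros with $\Rep\lambda>0$ are known for shocks of finite strength, see e.g.\ \cite{Ma83,FKS}. We know of no earlier example in which they occur for arbitrarily weak shocks of a genuinely nonlinear, strictly convex family.

\subsubsection{Method of proof and relations to previous work}
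We write the eigenvalue problem in the balanced flux variables of \cite{BHLZ} and split it into blocks whose coupling is of the order of the amplitude. The block that carries the shock converges to a linearized Burgers or Khokhlov--Zabolotskaya equation, to which the integrated energy estimate of \cite{Go} applies. Reductions to such limit problems go back to \cite{FSz02,PZ04,FSz10}.

The new part of the analysis concerns glancing blocks. A short argument with characteristic polynomials shows that a nonresonant block is harmless, whatever its order of glancing. At a resonance the eigenvalue problem reduces to one scalar equation. The sign of $\kappa_1$ tells whether the shock absorbs or emits the glancing wave. The number $\kappa_2$ measures a second-order interaction with evanescent waves, which moves the emitted mode off the imaginary axis.

That inviscid instability implies viscous instability is a principle due to Zumbrun and Serre \cite{ZS99}. Our nonlinear arguments use the damping estimates of \cite{S24,SZ} and follow the schemes of \cite{KK98,GMWZ05,Z07} for stability and of \cite{FSV} for instability.

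\subsubsection{Future directions}
We do not treat degenerate resonances, such as those with $\kappa_1=0$, or families with indefinite curvature. In the neutral case we prove spectral stability only. Our unstable systems are coupled acoustic systems built for the purpose, and it would be interesting to find amplifying resonances in a physical model.

\subsection{Plan of the paper}
Section \ref{s:2} contains the assumptions and the spectral theorem. Section \ref{s:3} gives the block decomposition. Section \ref{s:4} treats all blocks except the resonant ones. These are analyzed in Section \ref{s:5}, which ends with the examples. Section \ref{s:6} contains the nonlinear results.

\section{Setting}\label{s:2}

\subsection{Notation}
We write $x=x_1$ and $y=(x_2,\dots,x_d)$. The variables dual to $t,x,y$ are $\lambda,\xi,\eta$. We put $k=(\xi,\eta)$, $\zeta=(\lambda,\eta)=\rho\hat\zeta$ with $\rho=|\zeta|$, $\hat\gamma=\Rep\hat\lambda$, and
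\[
M_c=\{\zeta\ne0:\ \Rep\lambda\ge-c\rho^2/(1+\rho^2)\}.
\]
A shock with speed $s$ and end states $u_\pm$ is \emph{sufficiently weak} if $(s,u_-,u_+)$ is sufficiently close to $(s_*,u_*,u_*)$. The symbol $o(1)$ refers to this limit. Equations are written in the frame moving with speed $s$. We regard $s$ as a component of the state and suppress it.

\subsection{Assumptions on the equations}
The spectral analysis applies to any system for $U=(w,z)\in\R^n\times\R^{n'}$ of the form
\begin{equation}\label{ck}
\partial_xw+\partial_tF^0+\sum_{j\ge2}\partial_{x_j}F^j=0,\qquad \partial_xz=g,
\end{equation}
where $F^\alpha$ and $g$ are smooth functions of $U$ and of finitely many of its $(t,y)$-derivatives. We write $F^\alpha(U)$, $g(U)$ for their values when these derivatives vanish.

If $\det B^{11}\ne0$, then \eqref{hh} has this form with $z=u$ and $w=f^1-\sum_\beta B^{1\beta}\partial_{x_\beta}u$. So do noncharacteristic relaxation systems, with $U$ the normal flux, and noncharacteristic systems with real viscosity, with $w$ the total normal flux and $z$ the parabolic variables.

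A profile is a solution $\bar U(x)$ with constant $w$ and limits $U_\pm$. Its eigenvalue problem is
\begin{equation}\label{ev}
W'=G(\bar U(x),\zeta)W,\qquad
G=\begin{pmatrix}-\lambda DF^0-i\sum_j\eta_jDF^j+O(\rho^2)\\ Dg+O(\rho)\end{pmatrix},
\end{equation}
where $G$ is a polynomial in $(\lambda,i\eta)$ with real coefficients. We put $S=\diag(\rho^{-1}I_n,I_{n'})$.

\smallskip
{\bf Condition (E).} $g(U_*)=0$ and $Dg(U_*)$ is onto, so the equilibria near $U_*$ form a manifold $\{U(u)\}$ with $u$ near $u_*\in\R^n$. Put $f^1=w(u)$, $f^\alpha=F^\alpha(U(u))$ for $\alpha\ne1$, $A^\alpha=Df^\alpha$, and
\[
\mP(u,\tau,\xi,\eta)=\tau A^0+\xi A^1+\textstyle\sum_{j\ge2}\eta_jA^j .
\]
Then $A^0$ is invertible, and the zeros $\tau=-a_j(u,k)$ of $\det\mP$ are real for real $k$.

\smallskip
{\bf Condition (D$^*$).} For $\Rep\lambda\ge0$, $\xi\in\R$ and $(\xi,\zeta)\ne0$, the matrix $i\xi-G(U_*,\zeta)$ is invertible. For small such $(\xi,\zeta)$ and all equilibria $U$ near $U_*$,
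\[
|(i\xi-G(U,\zeta))^{-1}|\le C(\xi^2+\rho^2)^{-1}.
\]

\smallskip
Using a basis that begins with the columns of $DU(u)$, one finds
\begin{equation}\label{det}
\det(\mu-G(U(u),\zeta))=c(u)\det\mP(u,\lambda,\mu,i\eta)+O(|(\mu,\zeta)|^{n+1}),\qquad c(u)\in\R\setminus\{0\}.
\end{equation}

For \eqref{hh} we call $u_*$ \emph{stable} as in \cite[Section 2.2]{SZ}. That is, $A^0$ and $-B^{00}$ are symmetric positive definite at $u_*$, both sides of \eqref{hh} have symbolic symmetrizers near $u_*$, and the dissipativity conditions (D1)--(D3) of \cite{FS21,S24} hold. Besides local well-posedness, we use two consequences only. One is Proposition \ref{damp} below. The other is that the dispersion relation at $u_*$ satisfies $\Rep\lambda\le-c|k|^2/(1+|k|^2)$.

\begin{lemma}\label{hhD}
If $u_*$ is a stable state of \eqref{hh}, $\det B^{11}\ne0$, and the $a_j$ have constant multiplicities, then (E) and (D$^*$) hold.
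\end{lemma}

\begin{proof}
Condition (E) is clear. For (D$^*$) it suffices to prove the same two statements for the Fourier--Laplace symbol of \eqref{hh}. Invertibility at $u_*$ follows from stability. Near the origin, the inverse symbol is $O((|\lambda|+|k|)^{-1})$ unless $\lambda+ia_j$ is small compared with $|k|$ for some $j$. In that case the Schur complement on the eigenspace of $a_j$ is
\[
(\lambda+ia_j)I+|k|^2\big(W_j(u,k/|k|)+\text{small terms}\big)
\]
with $W_j$ continuous. By the bound on the dispersion relation, the spectrum of $W_j$ lies in a half-plane $\Rep\ge c>0$ at $u_*$, and hence nearby. So the inverse is $O(|k|^{-2})$.
\end{proof}

\subsection{Assumptions on the profile}
We fix a family with the following properties.
\begin{enumerate}
\item[(G1)] At $u_*$, zero is a simple eigenvalue of $(A^0)^{-1}A^1$, with eigenvector $r$. The corresponding branch $a(u,\xi,\eta)$ satisfies $r\cdot\nabla_ua(u_*,1,0)>0$.
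\item[(G2)] The Hessian $D^2_\eta a(u_*,1,0)$ is definite.
\end{enumerate}
A dot denotes the derivative $r\cdot\nabla_u$ at $u_*$.

\begin{defi}
A real zero $(\tau_0,\xi_0,\eta_0)$ of $\det\mP(u_*,\cdot)$ with $(\tau_0,\eta_0)\ne0$ is \emph{glancing} if, for small $\gamma>0$, the zeros of $\xi\mapsto\det\mP(u_*,\tau_0-i\gamma,\xi,\eta_0)$ near $\xi_0$ do not all lie on one side of the real axis. It is a \emph{resonance} if in addition $r\cdot\nabla_u\det\mP=0$ there.
\end{defi}

On a branch of constant multiplicity, glancing means $\partial_\xi a_j=0$. On a simple branch, resonance means $\partial_\xi a_j=\dot a_j=0$. Consider a resonance with the following property.
\begin{enumerate}
\item[(R)] It lies on a simple branch $a_j$ with $\partial_\xi^2a_j\ne0$. No other glancing point has the same $(\tau_0,\eta_0)$, and $\tau_0+\eta_0\cdot\nabla_\eta a(u_*,1,0)\ne0$.
\end{enumerate}
Replacing the point by its negative if necessary, we always assume $\partial^2_\xi a_j<0$. Write $\mP(\xi)=\mP(u_*,\tau_0,\xi,\eta_0)$ and choose real columns $r_0,r_1$ and rows $l_0,l_1$ with
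\[
\mP(\xi_0)r_0=0,\quad \mP(\xi_0)r_1=-A^1r_0,\quad l_0\mP(\xi_0)=0,\quad l_1\mP(\xi_0)=-l_0A^1,\quad l_0A^1r_1=1 .
\]
Define
\begin{equation}\label{kappa}
\begin{aligned}
\kappa_1&=-\tfrac12\big(l_0\dot A^1r_0+l_1\dot\mP(\xi_0)r_0-l_0\dot\mP(\xi_0)r_1\big),\\
\kappa_2&=-\Imp\sum_{\Imp\xi<0}\operatorname{Res}_\xi\ \frac{l_0\dot\mP(\xi_0)\,\mP(\xi)^{-1}\dot\mP(\xi)r_0}{(\xi-\xi_0)^2}.
\end{aligned}
\end{equation}
These numbers do not depend on the choices, since $l_0\dot\mP(\xi_0)r_0=0$.

\begin{defi}
A resonance satisfying (R) is
\begin{itemize}
\item \emph{absorbing} if $\kappa_1<0$;
\item \emph{neutral} if $\kappa_1>0$ and $\det\mP(\xi)$ has only real zeros;
\item \emph{damped} if $\kappa_1>0$ and $\kappa_2>0$;
\item \emph{amplifying} if $\kappa_1>0$ and $\kappa_2<0$.
\end{itemize}
It is \emph{nondegenerate} if it is of one of these four types. Near it, $\partial_\xi a_j=0$ defines $\xi=\xi(\eta)$. It is \emph{transversal} if $\eta\mapsto\dot a_j(\xi(\eta),\eta)$ has nonzero gradient at $\eta_0$.
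\end{defi}

\begin{lemma}\label{extreme}
If $a(u_*,1,0)$ is the smallest or the largest eigenvalue, there are no glancing points. If moreover $n\ge2$ and multiplicities are constant, then (G2) holds automatically.
\end{lemma}

\begin{proof}
For $\Imp\tau<0$, the polynomial $\xi\mapsto\det\mP$ has degree $n-1$ and no real zeros. At $\eta=0$ its zeros lie on one side of the real axis. By continuity they do so for all $\eta$. This proves the first claim.

Let $\eta\neq0$ and suppose $a(u_*,1,t\eta)=c_1t+c_pt^p+\dots$ with $c_p\ne0$ and $p\ge2$. For $\tau=-c_1-i\gamma$ with small $\gamma>0$, there are $p-1$ large zeros, with $c_p\xi^{1-p}\sim i\gamma$. If $p\ge3$ they lie on both sides of the axis, so $p=2$. If instead $a(u_*,1,t\eta)$ is linear in $t$, then by analyticity $a$ is linear on a plane, and $a(u_*,-1,0)=-a(u_*,1,0)$. Then the smallest and largest eigenvalues coincide, which is impossible.
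\end{proof}

\begin{lemma}\label{profile}
Assume (E), (D$^*$), (G1). Then $g_z(U_*)$ has the simple eigenvalue $0$ and no other imaginary eigenvalue. Let $\alpha(U)$ be the continuation of this eigenvalue. Every sufficiently weak Lax shock of the family has a profile near $U_*$. Put $\eps=\alpha(U_-)$ and $u_+-u_-=hr+o(h)$. Then $h<0$, $\eps\asymp|h|$, and after a translation
\begin{equation}\label{prof}
|\bar U'(x)|\le C\eps^2e^{-\eps|x|/2},\qquad \alpha(\bar U(x))/\eps=-\tanh(\eps x/2)+o(1).
\end{equation}
The direction of $\bar U'$ converges uniformly to that of $-DU(u_*)r$, and all derivatives of $\bar U$ tend to zero uniformly.
\end{lemma}

\begin{proof}
We follow \cite{MP85}. The kernel of $g_z(U_*)$ is spanned by the $z$-part of $DU r$. Since $Dg$ is onto, a Jordan chain of length two for $g_z$ would give one of length three for $G(U_*,0)$. This contradicts (D$^*$), as does any other imaginary eigenvalue.

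By \eqref{det} at $\zeta=0$, $\alpha(U(u))$ is a nonzero multiple of $a(u,1,0)$. The factor is positive by \eqref{sign} below. By (G1), the flow of $z'=g(w,z)$ on its one-dimensional center manifold is therefore $p'=(p-p_-)(p-p_+)\chi(p)$ with $\chi\ne0$. Hence $\theta=(p-p_-)/(p_+-p_-)$ satisfies $\theta'=\eps(1+O(\eps))\theta(1-\theta)$, and $\alpha(\bar U)=\eps(1-2\theta)+O(\eps^2)$. The claims follow.
\end{proof}

\subsection{Consistent splitting and Evans function}
Fix $R>0$. There is $c_0>0$ such that, for equilibria $U$ near $U_*$, $\xi\in\R$ and $\zeta\in M_{c_0}$ with $\rho\le R$,
\begin{equation}\label{const}
|(i\xi-G(U,\zeta))^{-1}|\le C\rho^{-2},\qquad |(i\xi-G(U,\zeta))^{-1}F|\le C\rho^{-1}|SF| .
\end{equation}
Indeed, the bound in (D$^*$) extends to this set by compactness and a Neumann series, and large $\xi$ are trivial. For the second bound it remains to consider $F=(0,F_z)$. Choose $W_0$ with $-G(U,0)W_0=F$ and $|W_0|\le C|F|$. Then
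\[
(i\xi-G)^{-1}F=W_0+(i\xi-G)^{-1}O(|\xi|+\rho)W_0,
\]
which gives the claim.

So $G(U_\pm,\zeta)$ have no imaginary eigenvalues, and they have equally many stable ones. Let $E^\pm(\zeta)$ be the spaces of values at $x=0$ of solutions of \eqref{ev} that decay at $\pm\infty$. Let $D(\zeta)$ be the modulus of the determinant formed from orthonormal bases of $E^+$ and $E^-$. Its zeros are the eigenvalues. The bound $D\ge c\rho$ is the uniform Evans condition of \cite{GMWZ05}, which corresponds to (S7) in \cite{SZ}.

\begin{theo}\label{main}
Assume (E), (D$^*$), (G1), (G2).
\begin{enumerate}
\item[(i)] Suppose that all resonances are nondegenerate and none is amplifying. For every $R$ there is $c>0$ such that, for all sufficiently weak shocks, $D\ne0$ on $M_c\cap\{\rho\le R\}$. If no resonance is neutral, then $D\ge c'\rho$ on this set, with $c'>0$ depending on the shock.
\item[(ii)] Suppose that there is an amplifying resonance. Then there are arbitrarily weak shocks whose Lopatinski determinant has a zero $(\hat\lambda,\hat\eta)=(i\tau_0,\eta_0)+o(1)$ with
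\begin{equation}\label{rate}
\Rep\hat\lambda=\big(\tfrac14|\partial_\xi^2a_j|\,\kappa_1|\kappa_2|+o(1)\big)|h|^3>0 .
\end{equation}
For all small $\rho>0$, their profiles have an eigenvalue $\lambda=\rho\hat\lambda+o(\rho)$ at $\eta=\rho\hat\eta$. If the resonance is transversal, this holds for every sufficiently weak shock.
\end{enumerate}
\end{theo}

For stable states of \eqref{hh} there are no eigenvalues with $\Rep\lambda\geq0$ and $\rho\ge R$, where $R$ does not depend on the shock; see Section \ref{s:6}.

\section{Block decomposition}\label{s:3}
In Sections \ref{s:3}--\ref{s:5} we treat $\hat\zeta$ and $\rho\ge0$ as independent variables, with $\zeta=\rho\hat\zeta$ and $\hat\zeta$ near a base point $\hat\zeta_0\ne0$ with $\hat\gamma_0\ge0$.

\subsection{Fast modes}
For $(U,\zeta)$ near $(U_*,0)$, let $\Pi$ be the spectral projector of $G$ for the $n+1$ eigenvalues near zero. Let $\tilde w$ be the $w$-part of $\Pi W$. Let $\tilde z$ be the $z$-part of $\Pi W$ paired with a left null vector of $g_z(U_*)$. Let $z_f$ be coordinates of $(I-\Pi)W$.

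The map $T_1:W\mapsto(\tilde w,\tilde z,z_f)$ is invertible, and it is analytic in $(\lambda,i\eta)$ with real coefficients. At $\zeta=0$, the range of $I-\Pi$ lies in that of $G$, and hence in $\{w=0\}$. So
\begin{equation}\label{w}
\tilde w=w+O(\rho)W .
\end{equation}
With $q=\tilde w/\rho$, the system with frozen $U$ becomes $z_f'=G_fz_f$, where $G_f$ is uniformly hyperbolic, together with
\[
\begin{pmatrix}q\\ \tilde z\end{pmatrix}'=\bG\begin{pmatrix}q\\ \tilde z\end{pmatrix},\qquad
\bG=\begin{pmatrix}\rho E&e\\ \rho\ell&\alpha\end{pmatrix}.
\]
The entries are smooth in $(U,\hat\zeta,\rho)$. At $\rho=0$, $\alpha$ is the eigenvalue of Lemma \ref{profile}, $\ell$ is real, and $E,e$ are linear in $(\hat\lambda,i\hat\eta)$ with real coefficients. Put
\[
\mathsf d(\hat\mu)=\rho^{-n}\det(\rho\hat\mu-\bG)=\det(\hat\mu-E)\big(\rho\hat\mu-\alpha-\ell(\hat\mu-E)^{-1}e\big).
\]
By \eqref{det}, at $\rho=0$ and at equilibria, $\mathsf d$ is a nonzero real multiple of $\det\mP(u,\hat\lambda,\hat\mu,i\hat\eta)$. At $u_*$ and for large $\xi$,
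\[
a(\xi,\eta)=\eta\cdot\nabla_\eta a+\tfrac1{2\xi}D_\eta^2a(\eta,\eta)+O(\xi^{-2}).
\]
Comparing leading coefficients, we find that at $\rho=0$
\begin{equation}\label{le}
\ell e=\big(\hat\lambda+i\mathsf c(U)\cdot\hat\eta\big)/b(U),
\end{equation}
with $b\ne0$ and $\mathsf c$ real and $\mathsf c(U_*)=\nabla_\eta a$. If $\ell e=0$ at the base point, then $\ell Ee$ is real there, and it is nonzero by (G2). So at the base point $\mathsf d$ has degree $n-m$, where $m=1$ if $\ell e\ne0$ and $m=2$ otherwise.

At $U_*$ and $\eta=0$, the equation $\det(\mu-\bG)=0$ has a root $\lambda=b\mu^2+O(\mu^3)$. Thus (D$^*$) forces $b>0$. At a nearby equilibrium and $\rho=0$, the large zero of $\mathsf d$ is asymptotic both to $-\hat\lambda/(b\alpha)$ and to $-\hat\lambda/a$. Hence
\begin{equation}\label{sign}
\alpha(U(u))=(1+o(1))\,a(u,1,0)/b,\qquad b>0 .
\end{equation}

\subsection{Finite and principal modes}
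Choose $\mu_0$ with $\mathsf d(\mu_0)\ne0$ at the base point. The matrix
\[
M=\rho(\bG-\rho\mu_0)^{-1}=\begin{pmatrix}I&0\\0&\rho\end{pmatrix}\begin{pmatrix}E-\mu_0&e\\ \ell&\alpha-\rho\mu_0\end{pmatrix}^{-1}
\]
is smooth down to $\rho=0$ and commutes with $\bG$. At the base point its eigenvalues are $(\hat\mu_j-\mu_0)^{-1}$, where $\hat\mu_j$ runs over the zeros of $\mathsf d$, and $0$ with multiplicity $m+1$. Its spectral projectors split $\bG$ smoothly into \emph{finite blocks} $\rho H_j$, one for each distinct $\hat\mu_j$, and a \emph{principal block}. At the base point, $\hat\mu_j$ is the only eigenvalue of $H_j$.

At $\rho=0$ the last row of $M$ vanishes. So $\tilde z=O(\rho)$ on the finite blocks, and the $\tilde z$-part of the principal projection is
\begin{equation}\label{z}
z_P=\tilde z+O(\rho)(q,\tilde z).
\end{equation}
Complete $z_P$ to coordinates $(Y_P,z_P)\in\C^m\times\C$ on the principal block. Let $Y$ collect coordinates on the finite blocks, and call this change of variables $T_2$.

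At $\rho=0$ the vector $\bG(q,\tilde z)$ depends on $\tilde z$ only. So the principal block has the same form as $\bG$, with entries $E_P,e_P,\ell_P,\alpha_P$. Comparing the traces of $\bG$ and $\bG^2$ in the two sets of coordinates gives
\begin{equation}\label{trace}
\alpha_P=\alpha+O(\rho),\qquad \ell_Pe_P=\ell e+O(|\alpha|+\rho).
\end{equation}
Also $\mathsf d=\mathsf d_P\prod_j\det(\hat\mu-H_j)$, where $\mathsf d_P$ is defined like $\mathsf d$. So $\mathsf d_P$ is constant at the base point and equals the leading coefficient of $\mathsf d$. For $m=2$ this means that, at the base point, $\ell_Pe_P=0$ and $\ell_PE_Pe_P=\ell Ee$ is real and nonzero.

\begin{lemma}\label{count}
For $\rho>0$ and $\zeta\in M_{c_0}$, no block has an imaginary eigenvalue at $U_\pm$, and each block has as many stable eigenvalues at $U_+$ as at $U_-$. The eigenvalues of a finite block all lie on one side of the imaginary axis, unless $\hat\lambda_0=i\tau_0$, $\hat\mu_j=i\xi_0$ and $(\tau_0,\xi_0,\hat\eta_0)$ is glancing.
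\end{lemma}

\begin{proof}
Move $U_\pm$ to $U_*$ through equilibria, then increase $\hat\gamma$ slightly, and then let $\rho\to0$. By \eqref{const} and hyperbolicity, no eigenvalue meets the axis.
\end{proof}

\subsection{The rescaled system}
Let $\rho\le K\eps$ and $\sigma=\rho/\eps$. From now until the end of Section \ref{s:5}, we use $\eps x$ as independent variable and call it $x$ again. Put
\[
Z=z_P/\eps,\qquad Z_f=z_f/\eps,\qquad X=(Y,Y_P,Z,Z_f).
\]
The dependence of $T_1,T_2$ on $\bar U(x)$ adds a term $\mB(x)X$ to the block diagonal system, with
\begin{equation}\label{B}
|\mB|\le C\eps e^{-|x|/2},\qquad|\partial_\rho\mB|\le Ce^{-|x|/2}.
\end{equation}
Indeed, the $x$-derivatives of $T_1,T_2$ are $O(\eps e^{-|x|/2})$ by \eqref{prof}. The division of $\tilde w$ by $\rho$ is compensated by \eqref{w}. The division by $\eps$ enlarges only the entries by which $(Y,Y_P)$ enter the equations for $z_P$ and $z_f$. These entries carry a factor $\rho$, by \eqref{z} and because $\tilde w=\rho q$. The part of $\mB$ that comes from $T_1$ contributes only $O(\eps^2e^{-|x|/2})$ to the equations for $Y$.

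We have $|SW|\le C|X|$, and a source $F$ in \eqref{ev} becomes a source of size $C\eps^{-2}|SF|$. We use the norms
\[
\|X\|_\pm=\sup_xe^{\pm|x|/8}|X(x)| .
\]

\section{Resolvent estimates}\label{s:4}

\subsection{Reduction to small frequencies}
The following estimate is stated in the original variable $x$.

\begin{prop}\label{apriori}
Make the assumptions of Theorem \ref{main}(i). For every $K$ there is $c>0$ such that the following holds for sufficiently weak shocks and $\zeta\in M_c$ with $\rho\le K\eps$. Equation \eqref{ev} has no nontrivial bounded solution. If no resonance is neutral, then bounded solutions of $W'=GW+F$ satisfy
\[
\sup e^{-\eps|x|/8}|SW|\le\eps^{-5}\sup e^{\eps|x|/8}|SF| .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We have $|S(G(\bar U,\zeta)-G(U_-,\zeta))|\le C\eps$. By \eqref{const} and Plancherel's identity, decaying solutions of \eqref{ev} satisfy $\|W\|_{L^2}\le C\eps\rho^{-1}\|W\|_{L^2}$. So $D\ne0$ for $K\eps\le\rho\le R$ if $K$ is large. The proposition covers $\rho\le K\eps$.

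For the lower bound, fix the shock. By continuity it suffices to consider $\rho\to0$. Join decaying solutions on the two half-lines, and remove the jump at $x=0$ with a cutoff function. Since $SGS^{-1}$ is bounded, the proposition shows that $SE^+$ and $SE^-$ are uniformly transversal. Thus $\rho^{-n}D\ge c\,v_+v_-$, where $v_\pm$ is the factor by which $S$ expands volumes in $E^\pm$.

Let $n_\pm$ be the number of decaying modes at $\pm\infty$ whose exponents tend to zero with $\rho$. Since $\alpha(U_-)>0>\alpha(U_+)$, we have $n_++n_-=n-1$. By the conjugation lemma \cite{MZ05}, these modes converge as $\rho\to0$ to solutions with constant $w$ and limits in $\ker G(U_\pm,0)$. On this kernel $|w|\ge c|W|$, because $A^1(u_\pm)$ is invertible. So $|w|\ge c|W|$ on an $n_\pm$-dimensional subspace of $E^\pm$. Hence $v_\pm\ge c\rho^{-n_\pm}$ and $D\ge c\rho$.
\end{proof}

We prove Proposition \ref{apriori} by contradiction. If it fails, there is a sequence of shocks and frequencies with $\eps\to0$, $\sigma\le K$ and $\hat\gamma\ge-o(\rho)$, together with bounded solutions of the rescaled system such that $\|X\|_-=1$. Their sources have $\|\cdot\|_+$-norm $O(\eps^3)$, and they vanish if a neutral resonance is present. We pass to subsequences freely and assume $\hat\zeta\to\hat\zeta_0$.

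By \eqref{B}, each block satisfies its own equation up to a source $f$ with $\|f\|_+\le C\eps$. We shall show that each block tends to zero in $\|\cdot\|_-$. For $Z_f$ this is clear, since $G_f$ converges uniformly to a constant hyperbolic matrix.

\subsection{Finite blocks}
Let $Y$ now denote a single finite block. Since $H(x)-H_\pm=O(\eps e^{-|x|/2})$ for $\pm x>0$,
\begin{equation}\label{Y}
Y'=\sigma H_\pm Y+f\quad\text{for }\pm x>0,\qquad\|f\|_+\le C\eps .
\end{equation}
Suppose that all eigenvalues are stable. Then $|e^{tH_\pm}|\le C(1+t)^n$ for $t\ge0$, and integration from $-\infty$ gives $|Y|\le C\eps(1+|x|)^n$. The case where all are unstable is symmetric.

For a glancing block, all eigenvalues tend to $i\xi_0$, so $|e^{\sigma xH_\pm}|\le Ce^{|x|/16}$ for all real $x$. Integration from $\pm\infty$ gives
\begin{equation}\label{data}
\begin{gathered}
Y(x)=e^{\sigma xH_\pm}Y_\pm+O(\eps e^{-|x|/8})\quad\text{for }\pm x>0,\\
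Y_+-Y_-=\int_\R e^{-\sigma xH_{\operatorname{sgn}x}}f\,dx=O(\eps).
\end{gathered}
\end{equation}
Since $Y$ is bounded, $Y_+$ lies in the stable space of $H_+$ and $Y_-$ in the unstable space of $H_-$.

\begin{lemma}
If the glancing point is not a resonance, then $Y_\pm\to0$.
\end{lemma}

\begin{proof}
Factor the characteristic polynomials of $H_\pm$ into monic stable and unstable parts, $p_\pm=p_\pm^sp_\pm^u$. By Lemma \ref{count}, $p_+^u$ and $p_-^u$ have the same degree. All their zeros tend to $i\xi_0$, so the coefficients of
\[
\pi=p_+^s(p_+^u-p_-^u)
\]
tend to zero. We have $\pi(H_+)Y_+=0$. By the Cayley--Hamilton theorem,
\[
\pi(H_-)Y_-=p_+(H_-)Y_-=(p_+-p_-)(H_-)Y_- .
\]
Therefore
\[
(p_+-p_-)(H_-)Y_-=\pi(H_-)Y_--\pi(H_+)Y_+=o(\eps),
\]
because $H_+-H_-$ and $Y_+-Y_-$ are $O(\eps)$. Now $(p_+-p_-)/h$ converges to a polynomial whose value at $i\xi_0$ is a nonzero multiple of $r\cdot\nabla_u\det\mP\ne0$. So $(p_+-p_-)(H_-)/h$ has a bounded inverse, and $Y_-\to0$. Then $Y_+\to0$ by \eqref{data}.
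\end{proof}

\subsection{The principal block}
For $m=2$ write $Y_P=\psi e_P+\sqrt\eps\,\varphi E_Pe_P$ and $\omega=\sigma/\sqrt\eps$. The equations become
\begin{equation}\label{P}
\begin{aligned}
\varphi'&=\omega\psi+O(\sigma)\varphi+f_1,\\
\psi'&=Z+O(\sigma\sqrt\eps)\varphi+f_2,\\
Z'&=\bar\alpha Z+\Lambda\psi+\mathsf k\omega\varphi+f_3,
\end{aligned}
\end{equation}
with $\|f_1\|_+\le C\sqrt\eps$ and $\|f_2\|_+,\|f_3\|_+\le C\eps$. Here $\mathsf k=\ell_PE_Pe_P$ has a real nonzero limit. By \eqref{prof}, \eqref{le} and \eqref{trace},
\begin{equation}\label{Lam}
\bar\alpha=-\tanh\frac x2+o(1)+O(\sigma),\qquad
\Lambda=\frac{\rho\,\ell_Pe_P}{\eps^2}=\frac{\lambda+i\mathsf c(U_-)\cdot\eta}{b(U_-)\eps^2}+O(\sigma).
\end{equation}
All coefficients have $x$-derivatives $O(e^{-|x|/2})$. For $m=1$ we write $Y_P=\psi e_P$, omit $\varphi$ and set $\omega=0$. The equation for $\psi$ then contains a term $O(\sigma)\psi$.

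\begin{lemma}
$\|(Y_P,Z)\|_-\to0$.
\end{lemma}

\begin{proof}
Put $\delta=|\Lambda(0)|^{1/2}+\omega^{2/3}$, so that $\delta\le C\eps^{-1/2}$.

\emph{Case 1: $\delta\to\infty$.} In the variables $\tilde X=(\delta^{-1/2}\varphi,\psi,Z/\delta)$ the coefficient matrix is $\delta\mathbb A(x)$, where $\mathbb A'=O(\delta^{-1}e^{-|x|/2})$. The matrix $\mathbb A$ converges to a constant matrix with characteristic polynomial $\mu^3-\tilde\Lambda\mu-\mathsf k\tilde\omega^2$, or $\mu^2-\tilde\Lambda$ if $m=1$. Here $\Rep\tilde\Lambda\ge0$ and $(\tilde\Lambda,\tilde\omega)\ne0$.

A root $i\xi\ne0$ would give $\xi^2+\Rep\tilde\Lambda=0$. So the only possible imaginary root is a simple root at zero. Block diagonalize $\mathbb A(x)$ into a stable part, an unstable part and at most one scalar part. This creates coupling terms $O(\delta^{-1}e^{-|x|/2})\tilde X$.

The first two parts have exponential dichotomies. The scalar coefficient differs from its limits at $\pm\infty$ by $O(e^{-|x|/2})$, and the real parts of these limits have the same sign by Lemma \ref{count}. So its propagator is bounded in the direction of decay. Hence
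\[
\|\tilde X\|_-\le C\big(\eps^{1/2}\delta^{-1/2}+\eps\big)+C\delta^{-1}\|\tilde X\|_- ,
\]
and $\|(Y_P,Z)\|_-\le C\eps^{1/4}$.

\emph{Case 2: $\delta$ is bounded.} Then $\sigma\to0$. We show that $\mX=(\varphi,\psi,Z)$ tends to zero in $\|\cdot\|_-$. If not, normalize $\|\mX\|_-=1$; the sources still tend to zero. The coefficients converge uniformly to those of
\begin{equation}\label{KZ}
\varphi'=\omega\psi,\qquad\psi'=Z,\qquad Z'=-\tanh(x/2)Z+\Lambda\psi+\mathsf k\omega\varphi,\qquad\Rep\Lambda\ge0,
\end{equation}
with constants $\omega,\Lambda,\mathsf k$. At $\pm\infty$ the exponents of \eqref{KZ} solve $\mu^3\pm\mu^2-\Lambda\mu-\mathsf k\omega^2=0$, with one factor $\mu$ removed if $m=1$. As before, only $\mu=0$ can be imaginary. Call an exponent of \eqref{P} \emph{slow} if it tends to zero.

Apply variation of constants on each half-line, separately to the slow, stable and unstable parts. This gives
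\[
\mX(x)=e^{x\mathbb A_\pm}\mX_\pm+O(e^{-c|x|})\quad\text{for }\pm x>0,
\]
uniformly along the sequence. Here $\mathbb A_\pm$ are the limits of the coefficient matrix, and $\mX_\pm$ is a bounded combination of those slow modes that decay at $\pm\infty$. In particular $|\mX|\le Ce^{|x|/16}$. So $\mX$ converges to a nonzero solution of \eqref{KZ}. We claim that $\mX_\pm\to0$. If $\omega>0$ in the limit, or if $m=1$ and $\Lambda\ne0$, there are no slow modes. Two cases remain.

(a) Let $m=2$, $\omega\to0$ and $\Lambda\not\to0$. There is one slow mode at each end, and it tends to the $\varphi$-axis. The other two exponents lie on opposite sides of the imaginary axis. By Lemma \ref{count}, the slow mode decays at one end only, so one of $\mX_\pm$ vanishes. Since $\varphi$ is constant in the limit, both tend to zero.

(b) Let $\omega\to0$ and $\Lambda\to0$. At each end the remaining exponent tends to $\mp1$ and decays. By Lemma \ref{count}, exactly $m-1$ slow modes decay, counting both ends. For $m=1$ we are done. For $m=2$, one of $\mX_\pm$ vanishes, so $\varphi\equiv0$ in the limit. It suffices to show that the decaying slow exponent satisfies $|\mu|\le C\omega$. For then the first equation of \eqref{P} gives $|\psi|\le C|\varphi|$ on its eigenvector, and $Z=o(1)(|\varphi|+|\psi|)$ there.

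For $\omega\le|\mu|\ll1$, the characteristic equation at $\pm\infty$ reads
\[
\Lambda=\pm(1+o(1))\mu+O(\omega^2/|\mu|).
\]
So $|\mu|\gg\omega$ implies $|\Lambda|\gg\omega$, and $\mu$ is then the unique root with $|\mu\mp\Lambda|<|\Lambda|/10$. Now increase $\lambda$ continuously by the real amount $2b\eps^2|\Lambda|=o(\rho)$. By \eqref{Lam}, and since $\Rep\Lambda\ge-C\sigma=-o(|\Lambda|)$, the number $\Lambda$ keeps its order of magnitude and ends in the sector $\Rep\Lambda\ge|\Lambda|/2$. The root cannot cross the imaginary axis on the way. Hence $\pm\Rep\mu>0$, and the mode does not decay. This proves the claim.

The limit solution therefore decays exponentially. Multiply the last equation of \eqref{KZ} by $\bar\psi$, integrate, and take real parts. Since $\Rep\int\omega\varphi\bar\psi=\Rep\int\varphi\bar\varphi'=0$,
\[
\int|\psi'|^2+\Rep\Lambda\int|\psi|^2+\frac14\int\operatorname{sech}^2(x/2)|\psi|^2=0 .
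\]
So the limit vanishes, which is a contradiction.
\end{proof}

This proves Proposition \ref{apriori} unless $\hat\zeta_0$ belongs to a resonance.

\section{Resonances}\label{s:5}
Let $\hat\zeta_0=(i\tau_0,\eta_0)$ belong to a resonance satisfying (R). By complex conjugation we may assume the normalization $\partial_\xi^2a_j<0$. Then $m=1$, and there is exactly one glancing block, of size two. We write $\hat\lambda=i\tau$ with $\tau$ complex, and $\diag(H_j)=i\mK$.

\subsection{The transmission matrix}
On the finite blocks, $W/\rho$ is smooth at $\rho=0$. At an equilibrium, its value at $\rho=0$ lies in $\ker G(U,0)$, so it has the form $DU\,\mV Y$. By \eqref{ev},
\begin{equation}\label{V}
P\mV+A^1\mV\mK=0,\qquad q=A^1\mV Y,\qquad\text{where }P=\mP(u,\tau,0,\hat\eta).
\end{equation}
We choose the coordinates $Y$ analytic in $\tau$, and such that $\mV$ is real on the blocks of real roots when $\tau$ is real. In the glancing block we use a cyclic basis, so that for all values of the parameters
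\[
\mK_g=\xi_c+\begin{pmatrix}0&1\\ \Delta&0\end{pmatrix}.
\]
At equilibria, $\xi_c$ and $\Delta$ are real if $\hat\gamma=\rho=0$. At the base point, $\Delta=0$, $\partial_\tau\Delta=2/|\partial_\xi^2a_j|$, and $\dot\Delta=0$ by resonance.

We also have $\partial_\rho\Imp\Delta<0$ at the base point. Otherwise we could choose $\tau$ with $\hat\gamma\ge0$ such that $\Delta=O(\rho^2)$ and $\Imp\xi_c=O(\rho)$ at $U_*$. Then $|(\Rep\xi_c-\mK_g)^{-1}|\ge c\rho^{-2}$, whereas \eqref{const} bounds this by $C\rho^{-1}$. Hence, for $\hat\gamma\ge-o(\rho)$,
\begin{equation}\label{ImD}
-\Imp\Delta_\pm\asymp|\hat\gamma|+\rho .
\end{equation}
Let $\nu_\pm=\sqrt{\Delta_\pm}$ be the roots in the fourth quadrant. Since $\nu_\pm$ is small, $|\Imp\nu_\pm|\gg|\Imp\xi_c|$. So the glancing modes that decay at $+\infty$ and $-\infty$ are $(1,-\nu_+)$ and $(1,\nu_-)$, respectively.

Put $\mX=(\psi,Z,Z_f)$. Call a solution \emph{scattering} if $\mX$ and $Y-e^{i\sigma x\mK_\pm}Y_\pm$ are $O(e^{-|x|/8})$ as $x\to\pm\infty$, for some vectors $Y_\pm\in\C^{n-1}$.

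\begin{lemma}\label{trans}
There is $\delta>0$ such that, for $0\le\rho\le\delta\eps^2$, each $Y_-$ determines a unique scattering solution. The matrix defined by $Y_+=\bT Y_-$ is analytic in $\tau$, and $\bT=\bT^0+O(\rho)$. Here $\bT^0$ is defined by the linearized Rankine--Hugoniot condition
\begin{equation}\label{RH}
A^1_+\mV_+Y_+-A^1_-\mV_-Y_-\in\C J,\qquad J=\tau[f^0]+\textstyle\sum_j\hat\eta_j[f^j].
\end{equation}
An additional source $f$ changes $Y_+$ by $O(\|f\|_+)$.
\end{lemma}

\begin{proof}
The system $\psi'=Z+f_2$, $Z'=-\tanh(x/2)Z+f_3$ is uniquely solvable in the norm $\|\cdot\|_+$. Indeed, $Z$ is determined up to a multiple of $\operatorname{sech}^2(x/2)$, and this multiple is fixed by $\int(Z+f_2)=0$. Since $|\Lambda|\le C\delta$, the principal block has the same property, and so does the fast block. Integrating \eqref{Y} from $-\infty$ and using \eqref{B}, we obtain a contraction. Its fixed point satisfies $\|Y\|_-\le C|Y_-|$ and $\|\mX\|_+\le C\eps|Y_-|$.

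Let $|Y_-|=1$. The $\rho$-derivative of the principal and fast coefficients is $O(\eps^{-2})$, and it acts on $\mX=O(\eps)$. The $\rho$-derivative of $\sigma\mK$ is $O(\eps^{-1})$. Together with \eqref{B}, this gives $\|\partial_\rho X\|_-\le C/\eps$. In the integral \eqref{data} for $Y_+-Y_-$, the source $f$ is $X$ times a matrix that obeys the bounds \eqref{B}. Hence $\partial_\rho\bT=O(1)$.

At $\rho=0$, the equations for $SW$ in the original variable are
\[
z'=g_z(\bar U)z,\qquad (w/\rho)'=-i\big(\tau F^0_z+\textstyle\sum_j\hat\eta_jF^j_z\big)z .
\]
The decaying solutions $z$ are the multiples of $\bar z'$. Integrating the second equation gives \eqref{RH}.
\end{proof}

Let $L$ denote the non-glancing blocks that decay at $-\infty$, and put
\[
\bS=\bT_{gg}-\bT_{gL}\bT_{LL}^{-1}\bT_{Lg}.
\]
For $\zeta\in M_{c_0}$, the slow exponents of the principal block do not decay, by Lemma \ref{count}. So the bounded solutions are the scattering solutions with decaying data $Y_\pm$. The $L$-components of $Y_+$ vanish, and this determines those of $Y_-$. Thus $\zeta$ is an eigenvalue if and only if $\bS(1,\nu_-)^t$ is parallel to $(1,-\nu_+)^t$, that is,
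\begin{equation}\label{scalar}
\nu_+(\bS_{11}+\bS_{12}\nu_-)+\bS_{22}\nu_-=-\bS_{21}.
\end{equation}
The finite blocks account for all $n-1$ outgoing modes of the Lax shock. So by \eqref{RH}, equation \eqref{scalar} at $\rho=0$ and $\hat\gamma>0$ says that Majda's Lopatinski determinant \cite{Ma83} vanishes.

\begin{lemma}\label{expand}
For $\rho\le\delta\eps^2$ and $\hat\zeta\to\hat\zeta_0$, we have $\bS=I+O(\eps)$, $\Imp\bS=O(\eps^2+|\hat\gamma|+\rho)$, and
\[
-\bS_{21}=|h|\kappa_1+o(\eps),\qquad-\Imp\bS_{21}=h^2\kappa_2+o(\eps^2)+O(|\hat\gamma|+\rho).
\]
If $\det\mP(\xi)$ has only real zeros, then $\Imp\bS=O(|\hat\gamma|+\rho)$.
\end{lemma}

\begin{proof}
By Lemma \ref{trans} it suffices to consider $\bT^0$ for real $\tau$. We have $J=h(Pr+o(1))$, and (R) says that $Pr$ is not in the range of $A^1$. At the base point, define the $(n-1)\times n$ matrix $\mW$ by $\mW A^1\mV=I$ and $\mW Pr=0$. Testing on $r$ and on the range of $\mV$ shows that $\mW P=-\mK\mW A^1$. From \eqref{RH},
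\[
\bT^0=I-h\Omega+o(h),\qquad\Omega=\mW\dot A^1\mV+\mW A^1\dot\mV .
\]
The entries of $\bT^0$ between blocks of real roots are exactly real. Differentiating \eqref{V} gives
\begin{equation}\label{syl}
\Omega\mK-\mK\Omega+\dot\mK=-\mW\dot P\mV-\mK\mW\dot A^1\mV .
\end{equation}
The glancing columns of $\mV$ are $r_0,r_1$, and the glancing rows of $\mW$ are $l_1,l_0$. Subtracting the $(1,1)$ entry of \eqref{syl} from the $(2,2)$ entry gives $\Omega_{21}=-\kappa_1$. For any other block $j$, \eqref{syl} gives
\[
\Omega_{2j}(\mK_j-\xi_0)=-l_0\dot\mP(\xi_0)\mV_j,\qquad
(\xi_0-\mK_j)\Omega_{j1}=-(\mW_j\dot P+\mK_j\mW_j\dot A^1)r_0 .
\]
The matrix $\mP(\xi)^{-1}-\mV(\xi-\mK)^{-1}\mW$ is independent of $\xi$. So $-\Omega_{2j}\Omega_{j1}$ is the residue in \eqref{kappa} at the eigenvalue of $\mK_j$. Finally,
\[
-\bS_{21}=-\bT^0_{21}+h^2\sum_{j\in L}\Omega_{2j}\Omega_{j1}+o(h^2).
\]
Here $\bT^0_{21}$ and the terms from real roots are real. The other blocks in $L$ are those of the roots with $\Imp\xi<0$. If there are none, $\bS$ is real.
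\end{proof}

\subsection{End of the proof of Proposition \ref{apriori}}
All blocks except the glancing one tend to zero. In the glancing block, \eqref{data} gives $Y_\pm=y_\pm(1,\mp\nu_\pm)$, with $y_+=y_-+O(\eps)$ and $|y_-|\ge c$.

We evaluate the second component of the integral in \eqref{data}. Up to errors $o(1)e^{|x|/16}$, the second row of $e^{-\sigma xH_\pm}$ is $e^{-i\sigma\xi_0x}(0,1)$. Up to errors that are $o(1)$ in $\|\cdot\|_-$, the vector $X(x)$ is $y_-e^{i\sigma\xi_0x}$ times the first glancing basis vector. Moreover $\Delta(\bar U(x))-\Delta_\pm=o(\eps)e^{-|x|/2}$, because $\dot\Delta=0$. The component is therefore
\[
y_-\int\mB_{21}\,dx+o(\eps).
\]
Up to $o(\eps)$, this integral equals $h$ times a constant determined by the derivative of $T_2$ at the base point. In particular, the constant does not depend on $\sigma$. The same computation at $\rho=0$ identifies the integral with $\bT^0_{21}+o(\eps)=-|h|\kappa_1+o(\eps)$. Thus
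\[
(1+O(\eps))\nu_++\nu_-=|h|\kappa_1+o(\eps).
\]
Both $\nu_\pm$ lie in the fourth quadrant, so this is impossible if $\kappa_1<0$. If $\kappa_1>0$, it gives $\nu_\pm=O(\eps)$ and $\Imp\nu_\pm=o(\eps)$. Then by \eqref{ImD},
\begin{equation}\label{small}
|\hat\gamma|+\rho\le C\eps|\Imp\nu_\pm|=o(\eps^2).
\end{equation}
So Lemma \ref{trans} applies, and \eqref{scalar} holds up to the error $O(\eps^3)$ caused by the source. Take imaginary parts and use Lemma \ref{expand} and \eqref{small}:
\[
(1+o(1))(\Imp\nu_++\Imp\nu_-)=h^2\kappa_2+o(\eps^2).
\]
The left side is negative, so this is impossible if $\kappa_2>0$. At a neutral resonance there is no source, and the same computation gives zero on the right side. This is again a contradiction. \qed

\subsection{Proof of Theorem \ref{main}(ii)}
Set $\rho=0$. For $\hat\eta$ near $\eta_0$, let $\tau_g$ be the real solution of $\Delta_-(\tau_g,\hat\eta)=0$. We first arrange that
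\begin{equation}\label{tune}
\Delta_+(\tau_g,\hat\eta)=o(\eps^2).
\end{equation}
The quotient $\Delta_+(\tau_g,\hat\eta)/h$ converges uniformly to a nonvanishing multiple of $\dot a_j(\xi(\hat\eta),\hat\eta)$. In the transversal case, the intermediate value theorem therefore gives, for every sufficiently weak shock, a zero $\hat\eta=\eta_0+o(1)$.

In general we take $\hat\eta=\eta_0$ and the shocks with midpoint $u_*$. They exist by the implicit function theorem. By symmetry in $h$, they satisfy $u_\pm=u_*\pm hr/2+O(h^3)$ and $s=s_*+O(h^2)$. Since $\dot\Delta=0$ at the base point, $\tau_g=\tau_0+O(h^2)$ and $\Delta_+(\tau_g)=O(h^3)$.

Now take $\nu_-$ as the unknown, in the disc $\big|\nu_--|h|\kappa_1/2\big|\le|h|\kappa_1/4$. Define $\tau$ by $\Delta_-(\tau)=\nu_-^2$, and define $\nu_+$ as the square root of $\Delta_+(\tau)$ near $\nu_-$. By \eqref{tune}, $\nu_+=\nu_-+o(\eps)$ on a slightly larger disc. Both $\tau$ and $\nu_+$ are analytic in $\nu_-$ and real for real $\nu_-$. Hence
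\[
\Imp\nu_+=(1+o(1))\Imp\nu_-,\qquad |\hat\gamma|\le C\eps|\Imp\nu_-| .
\]
By Lemma \ref{expand}, equation \eqref{scalar} reads $2\nu_--|h|\kappa_1+o(\eps)=0$. By Rouch\'e's theorem it has exactly one root in the disc. Taking imaginary parts in \eqref{scalar} gives
\[
\Rep\nu_\pm=\big(\tfrac12\kappa_1+o(1)\big)|h|,\qquad\Imp\nu_\pm=\big(\tfrac12\kappa_2+o(1)\big)h^2 .
\]
Since $\kappa_2<0$, both $\nu_\pm$ lie in the open fourth quadrant, so the corresponding modes decay. Moreover
\[
\Rep\hat\lambda=-\Imp\tau=-\big(\tfrac12|\partial_\xi^2a_j|+o(1)\big)\Imp\nu_-^2,
\]
which is \eqref{rate}.

Finally, fix the shock. Near this root, \eqref{scalar} is analytic in $\tau$ and continuous in $\rho\ge0$. By Hurwitz's theorem the root persists for small $\rho>0$, where it is an eigenvalue. \qed

\subsection{An open set of unstable systems}
We consider systems in Godunov form, $f^\alpha=\nabla\Phi^\alpha$ with $D^2\Phi^0>0$. They are symmetric hyperbolic and have a strictly convex entropy.

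\begin{theo}\label{open}
Let $d\ge3$ and $n=3(d+1)$. There is a nonempty set of potentials, open in the $C^3$ topology near $u_*=0$, for which one family satisfies (G1), (G2) and has a transversal amplifying resonance. All sufficiently weak Lax shocks of this family are Hadamard unstable. Their profiles are spectrally unstable for every dissipation satisfying (E) and (D$^*$), for example for
\begin{equation}\label{reg}
\sum_{\alpha=0}^d\partial_{x_\alpha}f^\alpha(u)=\sum_{j=1}^d\partial_{x_j}^2u-\chi\partial_t^2u,\qquad\chi>0\text{ small}.
\end{equation}
For $d=2$ there is a strictly hyperbolic $6\times6$ system of the same form with arbitrarily weak unstable shocks.
\end{theo}

\begin{proof}
As linear part take three copies of the acoustic system
\[
\partial_tp+c_i\operatorname{div}v=0,\qquad\partial_tv+c_i\nabla p=0,\qquad 0<c_0<c_1<c_2 .
\]
In the frame moving with speed $s_*=c_0$, the branches are $-c_0\xi\pm c_i|k|$ and $-c_0\xi$. The branch $a=c_0(|k|-\xi)$ satisfies (G2), and $\nabla_\eta a=0$. Let $r$ be its unit eigenvector at $k=(1,0)$.

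The branch $a_j=-c_0\xi-c_1|k|$ has $\partial_\xi^2a_j<0$, and it is glancing at
\[
\xi_0=-c_0|\eta_0|(c_1^2-c_0^2)^{-1/2},\qquad\tau_0=|\eta_0|(c_1^2-c_0^2)^{1/2}.
\]
For $c>c_0$, the discriminant of $(\tau-c_0\xi)^2=c^2(\xi^2+|\eta|^2)$ in $\xi$ has the sign of $\tau^2-(c^2-c_0^2)|\eta|^2$. So at $(\tau_0,\eta_0)$ the copy with speed $c_2$ has a pair of non-real roots $\xi_e,\bar\xi_e$, with $\Imp\xi_e<0$. The remaining roots are real and not glancing. Fix $\eta_0$ neither parallel nor orthogonal to the $x_2$-axis.

In the moving frame, put
\[
\Phi^\alpha=\tfrac12u\cdot A^\alpha u+\tfrac12(r\cdot u)\,u\cdot N^\alpha u+\tfrac16\delta_{\alpha1}(r\cdot u)^3,
\]
\[
N^0=r_0\mathsf v^t+\mathsf vr_0^t,\qquad N^1=\vartheta I_1,\qquad N^2=\beta I_1,\qquad N^j=0\ \ (j\ge3).
\]
Here $I_1$ is the projector on the copy with speed $c_1$, $|r_0|=1$, and $\mathsf v$ is a real vector in the copy with speed $c_2$. Then $\dot A^\alpha=N^\alpha+\delta_{\alpha1}rr^t$, so (G1) holds, and $\dot a_j=\vartheta\xi+\beta\eta_2$.

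By symmetry of the matrices we may take $l_i=r_i^t/\mathcal N$, where $\mathcal N=r_0\cdot A^1r_1$. This gives $\kappa_1=-\vartheta/(2\mathcal N)$. Choose $\vartheta=\pm1$ such that $\kappa_1>0$. Then choose $\beta$ such that $\dot a_j=0$ at $(\xi_0,\eta_0)$. This resonance satisfies (R), and it is transversal because $\xi_0$ depends only on $|\eta_0|$. With $r_e$ a null vector of $\mP(\xi_e)$ and bilinear products,
\[
\kappa_2=-\Imp\frac{\tau_0^2\,(\mathsf v\cdot r_e)^2}{\mathcal N\,(r_e\cdot A^1r_e)(\xi_e-\xi_0)^2}.
\]
Since $\xi_e$ is not real, $\Rep r_e$ and $\Imp r_e$ are linearly independent. So $\mathsf v\cdot r_e$ takes every complex value, and we can choose $\mathsf v$ with $\kappa_2<0$.

These properties persist under small perturbations of the potentials. The simple branches and the transversal zero of $\dot a_j$ persist, and $\kappa_1,\kappa_2$ vary continuously. The other real roots stay non-glancing, because for $\Imp\tau<0$ no root can cross the real axis.

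For \eqref{reg}, which is written in the original frame, take $\chi<c_2^{-2}$. Then $u_*$ is stable \cite[Section 3.2]{FS21}, and $B^{11}=(1-\chi s^2)I$ in the moving frame. The symbol is $\lambda A^0+i\sum k_jA^j+|k|^2+\chi\lambda^2$. Fix $c_2<c_3<\chi^{-1/2}$ and let $\Rep\lambda\ge0$. If $|\Imp\lambda|\le c_3|k|$, the Hermitian part of the symbol is at least $c(\Rep\lambda+|k|^2)$. Otherwise its skew-Hermitian part is definite and of size at least $c|\Imp\lambda|$. For $\Rep\lambda\gg|k|+|\Imp\lambda|$ the Hermitian part is at least $c\Rep\lambda$. This gives (D$^*$), and Theorem \ref{main}(ii) applies.

For $d=2$, replace each acoustic system by the $2\times2$ system with matrices $c_i\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $c_i\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. This removes the branch $-c_0\xi$, so the system is strictly hyperbolic. For any $\eta_0\neq0$, the same construction gives an amplifying resonance.
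\end{proof}

\section{Non-linear stability and instability}\label{s:6}

\subsection{Statement}
We return to \eqref{hh} and to the original variable $x$. For a perturbation $v=u-\bar u$ in the moving frame, put $V=(v,v_t)$ and
\[
\|V\|_N=\|v\|_{H^{N+1}}+\|v_t\|_{H^N},\qquad|||V|||=\|V\|_N+\|V\|_{W^{1,1}\times L^1}.
\]

\begin{theo}\label{nonlin}
Let $u_*$ be a stable state of \eqref{hh} with $\det B^{11}\ne0$. Assume (G1), (G2), and let $N\ge[d/2]+4$.
\begin{enumerate}
\item[(i)] Suppose that the $a_j$ have constant multiplicities and that every resonance is absorbing or damped. For each sufficiently weak shock there are $\delta,C>0$ such that data with $|||V(0)|||\le\delta$ give a global solution with
\[
\|V(t)\|_N\le C(1+t)^{-(d-1)/4}\,|||V(0)||| .
\]
\item[(ii)] Suppose that (D$^*$) holds, and let the shock be a sufficiently weak one from Theorem \ref{main}(ii). There is $\delta>0$ such that, for some data with $|||V(0)|||$ arbitrarily small, the solution satisfies $\|v(T)\|_{L^2}\ge\delta$ at some time $T$.
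\end{enumerate}
\end{theo}

Part (ii) applies to \eqref{reg}. Part (i) does not follow by citing \cite[Theorem 5.1]{SZ}. That theorem assumes that the spatial symbol of the second-order operator is invertible in all directions, which fails if the operator has a characteristic speed below the speed of sound.

\begin{coro}\label{rel}
Consider a barotropic relativistic fluid model whose coefficients satisfy condition (C1) or (C2) of \cite[Theorem 1]{FS25}. This class includes models of \cite{FT14,FT18,BDN18,BDN19}. Assume that, at a rest state, the acoustic family is genuinely nonlinear and the speed of sound is not a characteristic speed of the second-order operator. Then all sufficiently weak Lax shocks near this state have profiles, and these are nonlinearly stable in $\R^3$ with rate $(1+t)^{-1/2}$.
\end{coro}

\begin{proof}
It is shown in \cite{FS25} that the rest state is stable, and stability is not affected by the substitution $x\mapsto x-st$. The assumption on the speeds means $\det B^{11}\ne0$. The relativistic Euler equations have constant multiplicities, and the acoustic families are extreme. Apply Lemma \ref{extreme} and Theorem \ref{nonlin}(i).
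\end{proof}

\subsection{Large frequencies}
Let $L$ be the linearized operator acting on $V$, and let $L_\eta$ be its Fourier transform in $y$. We use the following estimates from \cite[Lemma 4.12, Proposition 5.2 and its proof]{SZ}, see also \cite{S24}. Their proofs use only the stability of $u_*$ and the smallness of the profile.

\begin{prop}\label{damp}
Let $u_*$ be stable. There are $\theta,\delta_0,C>0$ such that, for sufficiently weak profiles,
\[
(\Rep\lambda+\theta)\|V\|_1^2\le C\big(\|(\lambda-L)V\|_1^2+\|V\|_0^2\big).
\]
Moreover, as long as $\|V\|_N\le\delta_0$, solutions of the nonlinear problem have an energy $\mathcal E\asymp\|V\|_N^2$ with $\mathcal E'\le-\theta\mathcal E+C\|V\|_0^2$.
\end{prop}

The first estimate holds for each $L_\eta$, with norms weighted in $\eta$. Also $\rho\|V\|_0\le C(\|V\|_1+\|(\lambda-L_\eta)V\|_0)$. Hence there is $R$, independent of the shock, such that $(\lambda-L_\eta)^{-1}$ is uniformly bounded in $\|\cdot\|_1$ for $\Rep\lambda\ge-\theta/2$ and $\rho\ge R$. Its existence follows by continuation from large $\Rep\lambda$.

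Next, $\frac d{dt}\langle v,v_t\rangle\ge\|v_t\|_{L^2}^2-C\|v\|_{L^2}\|V\|_1$. Replace $\mathcal E$ by $\mathcal E-C_1\langle v,v_t\rangle+C_2\|v\|_{L^2}^2$ with suitable constants, and interpolate. With a smaller $\theta$ we obtain
\begin{equation}\label{slave}
\|V(t)\|_N^2\le Ce^{-\theta t}\|V(0)\|_N^2+C\int_0^te^{-\theta(t-t')}\|v(t')\|_{L^2}^2\,dt' .
\end{equation}

\subsection{Proof of instability}
Let $\gamma_*>0$ be the supremum of the real parts of the eigenvalues of all $L_\eta$. By the high-frequency bound, it is attained at some $(\lambda_*,\eta_*)$. For each $\gamma'>\gamma_*$, the resolvent of $L$ is bounded on $\Rep\lambda\ge\gamma'$. By the Gearhart--Pr\"uss theorem, $\|e^{tL}\|_1\le Ce^{\gamma't}$.

Fix $\gamma=\frac23\gamma_*$ and $\gamma'<2\gamma$. Apply the Riesz projectors of $L_\eta$ for the spectrum near $\lambda_*$ to an eigenfunction, and superpose the results with a smooth cutoff in $\eta$ near $\eta_*$. The real or the imaginary part is a datum $V_0$ with $|||V_0|||<\infty$ whose linear evolution $v_0(t)$ has $e^{-\gamma t}\|v_0(t)\|_{L^2}$ unbounded.

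Choose a large time $T$ at which this function attains its maximum over $[0,T]$. Take $V(0)=\delta V_0/\|v_0(T)\|_{L^2}$. For fixed $\delta$, these data tend to zero as $T\to\infty$.

As long as $\|v(t)\|_{L^2}\le2\delta e^{-\gamma(T-t)}$, estimate \eqref{slave} gives $\|V(t)\|_N\le C\delta e^{-\gamma(T-t)}$. The nonlinear terms are then $O(\delta^2e^{-2\gamma(T-t)})$ in $H^1$. By Duhamel's formula and $\gamma'<2\gamma$, $v$ differs from the linear solution by at most $C\delta^2e^{-2\gamma(T-t)}$ in $L^2$. For small $\delta$ the bound therefore persists up to time $T$, and $\|v(T)\|_{L^2}\ge\delta/2$. \qed

\subsection{Small frequencies}
We now make the assumptions of part (i) and fix the shock. By Lemma \ref{hhD}, Theorem \ref{main} and the high-frequency bound, for $\eta\ne0$ the resolvent exists on and to the right of
\[
\Gamma_\eta=\{\lambda=i\tau-c_1\min(\tau^2+|\eta|^2,r_1^2):\ \tau\in\R\},
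\]
provided $c_1,r_1>0$ are small.

\begin{lemma}\label{low}
On the curved part of $\Gamma_\eta$ there is a function $\beta\ge1$, with $\int_{\Gamma_\eta\cap\{\rho\le r'\}}\beta\,|d\lambda|\le Cr'$ for all $r'$, such that the decaying solution of $W'=GW+F$ satisfies
\[
\|W\|_{L^2}\le C\beta\|SF\|_{L^1}.
\]
\end{lemma}

\begin{proof}
The matrices $\tilde G_\pm=SG(U_\pm,\zeta)S^{-1}$ split smoothly into a uniformly hyperbolic part and a slow part $\rho H(\hat\zeta,\rho)$. At $\rho=0$, $H$ is similar to $-\mP(u_\pm,\hat\lambda,0,i\hat\eta)(A^1)^{-1}$. On the slow subspace, $|S^{-1}X|\le C\rho|X|$. We claim that:
\begin{enumerate}
\item[(a)] the Green's function of $\partial_x-\rho H$ is bounded by $C\beta e^{-c\rho^2|x|}$;
\item[(b)] $\rho^2\int_0^\infty|e^{x\rho H}Y|^2dx\le C|Y|^2$ for $Y$ in the stable space, and likewise on $x<0$ for $Y$ in the unstable space.
\end{enumerate}
By \eqref{const}, all eigenvalues of $\rho H$ satisfy $|\Rep\mu|\ge c\rho^2$. We argue block by block near a base point with imaginary $\hat\lambda$. Blocks of non-real roots are trivial. A non-glancing block of $H$ is within $O(\rho)$ of a scalar matrix, by semisimplicity and constant multiplicity. Then (a) and (b) hold with $\beta=1$.

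A glancing block belongs to a simple branch. Indeed, a glancing point on a multiple branch at $u_*$ would be a degenerate resonance. So multiple branches have $\partial_\xi a_j\ne0$ on the unit sphere at $u_*$, and hence at $u_\pm$. The characteristic polynomial $p$ of the block therefore satisfies $\partial_{\hat\lambda}p\ne0$.

Its eigenvalues $\hat\mu_i$ are simple except at isolated $\lambda$. Their projectors are bounded by $C/|p'(\hat\mu_i)|\le C|d\mu_i/d\lambda|$, where $\mu_i=\rho\hat\mu_i$. So (a) holds with $\beta=1+\sum_i|d\mu_i/d\lambda|$. Along $\Gamma_\eta$, the real and imaginary parts of the $\mu_i$ are semialgebraic in $(\tau,\eta)$. They therefore have a uniformly bounded number of intervals of monotonicity in $\tau$. Since $|\mu_i|\le C\rho$, the integral bound on $\beta$ follows.

For (b), let $\mathcal Y=1_{x>0}e^{xH}Y$, so that $|\mathcal Y|\le C(1+x)^n|Y|$ and $\hat{\mathcal Y}=(i\xi-H)^{-1}Y$. Near the glancing root, $p(i\xi)$ is a nonvanishing multiple of $\hat\lambda-\hat\lambda_j(\xi,\hat\eta,\rho)$. By \eqref{const}, $\Rep(\hat\lambda-\hat\lambda_j)\ge c\rho$ if $c_1$ is small. Thus $(\hat\lambda-\hat\lambda_j)\hat{\mathcal Y}=\phi(\xi)$, where $\phi$ and its derivatives are $O(|Y|)$. With a smooth cutoff $\chi\ge0$ near the root,
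\[
c\rho\int\chi|\hat{\mathcal Y}|^2d\xi\le\Rep\int\langle\ch\phi,\hat{\mathcal Y}\rangle\,d\xi\le C|Y|^2 .
\]
The last step uses Plancherel's identity and the rapid decay of the inverse Fourier transform of $\chi\phi$. Away from the root, $|\hat{\mathcal Y}|\le C|Y|/(1+|\xi|)$. Rescaling $x$ gives (b).

Now let $X=SW$ and $\|SF\|_{L^1}=1$. Let $X^\pm$ be the solutions on $\R$ of $X'=\tilde G_\pm X+SF$. By (a),
\[
\|X^\pm\|_{L^\infty}+\|S^{-1}X^\pm\|_{L^2}\le C\beta .
\]
Patch $X^\pm$ together with a partition of unity and subtract the result from $X$. The difference has a source $O(\beta e^{-\eps|x|/2})$. So Proposition \ref{apriori} gives $|X|\le C\beta e^{\eps|x|/8}$. On $\pm x>0$, the function $X-X^\pm$ therefore solves the constant-coefficient equation with a source $O(\beta e^{-\eps|x|/4})$. It is the sum of a term $O(\beta e^{-c|x|})$ and a decaying homogeneous solution with data $O(\beta)$. Now (b) completes the proof.
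\end{proof}

\subsection{Proof of stability}
Let $\mM$ be the linearization of \eqref{hh}, in conservation form. Let $E(t)F$ be the solution of $\mM v=\delta(t)F$ that vanishes for $t<0$. Put $E_0=\partial_tE$ and $E_j=E\partial_{x_j}$. We claim that
\begin{equation}\label{lin}
\|E(t)F\|_{L^2}+(1+t)^{1/2}\sum_{\alpha=0}^d\|E_\alpha(t)F\|_{L^2}\le C(1+t)^{-(d-1)/4}\|F\|_{L^1\cap H^4}.
\end{equation}
We invert the Laplace transform along $\Gamma_\eta$. On the straight part the resolvent is bounded. The identity
\[
(\lambda-L)^{-1}=\lambda^{-1}+\lambda^{-2}\big(L+(\lambda-L)^{-1}L^2\big)
\]
shows, as in \cite{Z07,SZ}, that this part contributes $O(e^{-ct}\|F\|_{H^4})$.

On the curved part, consider $\mM(\zeta)v=F+\partial_xF^1$. As in \cite{KK98}, we absorb $F^1$ in the flux $w$. This gives \eqref{ev} with a source whose image under $S$ is $O(\rho^{-1}|F|+|F^1|)$. By Lemma \ref{low}, the integrand is bounded in $L^2_x$ by
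\[
C\beta\rho^{-1}e^{-c\rho^2t}\|F\|_{L^1}\ \text{ for }E,\qquad C\beta e^{-c\rho^2t}\|F\|_{L^1}\ \text{ for }E_\alpha .
\]
Summing over dyadic ranges of $\rho\ge|\eta|$, the integrals in $\lambda$ are bounded by $C\|F\|_{L^1}$ times
\[
e^{-c|\eta|^2t}\Big(1+\log_+\frac1{|\eta|\sqrt{1+t}}\Big)\qquad\text{and}\qquad(1+t)^{-1/2}e^{-c|\eta|^2t},
\]
respectively. Taking $L^2$ norms over $|\eta|\le r_1$ gives \eqref{lin}.

The perturbation satisfies $\mM v=\sum_\alpha\partial_{x_\alpha}Q^\alpha$ with $\|Q^\alpha\|_{L^1\cap H^4}\le C\|V\|_N^2$. Extending $v$ by zero to $t<0$, we obtain
\[
v(t)=E(t)F+\sum_\alpha E_\alpha(t)F^\alpha+\sum_\alpha\int_0^tE_\alpha(t-t')Q^\alpha(t')\,dt' ,
\]
where $F,F^\alpha$ are bounded in $L^1\cap H^4$ by $C|||V(0)|||$. For $d\ge2$,
\[
\int_0^t(1+t-t')^{-(d+1)/4}(1+t')^{-(d-1)/2}dt'\le C(1+t)^{-(d-1)/4}.
\]
Put $\mathcal Z(t)=\sup_{t'\le t}(1+t')^{(d-1)/4}\|V(t')\|_N$. By \eqref{lin} and \eqref{slave},
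\[
\mathcal Z\le C(|||V(0)|||+\mathcal Z^2)
\]
as long as $\|V\|_N\le\delta_0$. Local well-posedness \cite[Proposition 2.1]{SZ} and continuity of $\mathcal Z$ now prove Theorem \ref{nonlin}(i). \qed

\begin{thebibliography}{99}
\bibitem{BHLZ} B. Barker, J. Humpherys, G. Lyng, K. Zumbrun, \emph{Balanced flux formulations for multidimensional Evans function computations for viscous shocks}, arXiv:1703.02099.
\bibitem{B24} J. B\"arlin, \emph{Spectral stability of shock profiles for hyperbolically regularized systems of conservation laws}, arXiv:2208.12165.
\bibitem{BDN18} F. S. Bemfica, M. M. Disconzi, J. Noronha, \emph{Causality and existence of solutions of relativistic viscous fluid dynamics with gravity}, Phys. Rev. D 98 (2018), 104064.
\bibitem{BDN19} F. S. Bemfica, M. M. Disconzi, J. Noronha, \emph{Nonlinear causality of general first-order relativistic viscous hydrodynamics}, Phys. Rev. D 100 (2019), 104020.
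\bibitem{FKS} H. Freist\"uhler, F. Kleber, J. Schropp, \emph{Emergence of unstable modes for classical shock waves in isothermal ideal MHD}, Physica D 358 (2017).
\bibitem{FS21} H. Freist\"uhler, M. Sroczinski, \emph{A class of uniformly dissipative symmetric hyperbolic-hyperbolic systems}, J. Differential Equations 288 (2021).
\bibitem{FS25} H. Freist\"uhler, M. Sroczinski, \emph{Nonlinear stability of first-order relativistic viscous hydrodynamics}, arXiv:2406.00673.
\bibitem{FSz02} H. Freist\"uhler, P. Szmolyan, \emph{Spectral stability of small shock waves}, Arch. Ration. Mech. Anal. 164 (2002).
\bibitem{FSz10} H. Freist\"uhler, P. Szmolyan, \emph{Spectral stability of small-amplitude viscous shock waves in several space dimensions}, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{FSz11} H. Freist\"uhler, P. Szmolyan, \emph{The Lopatinski determinant of small shocks may vanish}, arXiv:1102.4279.
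\bibitem{FT14} H. Freist\"uhler, B. Temple, \emph{Causal dissipation and shock profiles in the relativistic fluid dynamics of pure radiation}, Proc. R. Soc. A 470 (2014), 20140055.
\bibitem{FT18} H. Freist\"uhler, B. Temple, \emph{Causal dissipation in the relativistic dynamics of barotropic fluids}, J. Math. Phys. 59 (2018), 063101.
\bibitem{FSV} S. Friedlander, W. Strauss, M. Vishik, \emph{Nonlinear instability in an ideal fluid}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).
\bibitem{Go} J. Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Ration. Mech. Anal. 95 (1986).
\bibitem{GMWZ05} O. Gu\`es, G. M\'etivier, M. Williams, K. Zumbrun, \emph{Multidimensional viscous shocks I: degenerate symmetrizers and long time stability}, J. Amer. Math. Soc. 18 (2005).
\bibitem{HX} F. Huang, L. Xu, \emph{Nonlinear stability of planar shock waves for the Navier--Stokes--Fourier equations in $\R^3$}, arXiv:2611.11383.
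\bibitem{KK98} G. Kreiss, H.-O. Kreiss, \emph{Stability of systems of viscous conservation laws}, Comm. Pure Appl. Math. 51 (1998).
\bibitem{Ma83} A. Majda, \emph{The stability of multidimensional shock fronts}, Mem. Amer. Math. Soc. 275 (1983).
\bibitem{MP85} A. Majda, R. Pego, \emph{Stable viscosity matrices for systems of conservation laws}, J. Differential Equations 56 (1985).
\bibitem{Me90} G. M\'etivier, \emph{Stability of multidimensional weak shocks}, Comm. Partial Differential Equations 15 (1990).
\bibitem{MZ05} G. M\'etivier, K. Zumbrun, \emph{Large viscous boundary layers for noncharacteristic nonlinear hyperbolic problems}, Mem. Amer. Math. Soc. 175 (2005).
\bibitem{PZ04} R. Plaza, K. Zumbrun, \emph{An Evans function approach to spectral stability of small-amplitude shock profiles}, Discrete Contin. Dyn. Syst. 10 (2004).
\bibitem{S24} M. Sroczinski, \emph{Global existence and decay of small solutions for quasi-linear second-order uniformly dissipative hyperbolic-hyperbolic systems}, arXiv:2301.01685.
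\bibitem{SZ} M. Sroczinski, K. Zumbrun, \emph{Non-linear stability of shock profiles in dissipative hyperbolic-hyperbolic systems}, arXiv:2510.09287.
\bibitem{Z07} K. Zumbrun, \emph{Planar stability criteria for viscous shock waves of systems with real viscosity}, in: Hyperbolic Systems of Balance Laws, Lecture Notes in Math. 1911, Springer, 2007.
\bibitem{ZS99} K. Zumbrun, D. Serre, \emph{Viscous and inviscid stability of multidimensional planar shock fronts}, Indiana Univ. Math. J. 48 (1999).
\end{thebibliography}

\end{document}
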